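# The focusing cubic fourth-order NLS on the line is well-posed in $H^s$ if and only if $s\ge-\frac12$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Seong proved that the cubic fourth-order NLS on $\mathbb R$ is globally well-posed in $H^s$ for $s\ge-\frac12$, one derivative above scaling. He left open whether a continuous flow exists below this exponent. We show that for the focusing equation it does not. For every $s<-\frac12$, a dense set of data in $H^s$ admits a continuum of distinct solutions, each a strong limit of smooth solutions. The mechanism is an inverse cascade of perturbations, amplified by modulational instability and transmitted between scales by a six-wave resonance.

## 1. Introduction

We study the focusing equation
$$i\partial_tu=\partial_x^4u-|u|^2u,\qquad x\in\mathbb R. \tag{1.1}$$
Its scaling exponent is $s=-\frac32$. The following is known for both signs of the nonlinearity.

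- Seong [15] proved global well-posedness in $H^s$ for $s\ge-\frac12$, and failure of *uniform* continuity of the flow for $-\frac{15}{14}<s<-\frac12$.
- Seong [16] proved a priori bounds and existence of weak solutions for $-\frac34<s<-\frac12$. He left uniqueness and continuous dependence open, and named the range between $H^{-3/2}$ and $H^{-1/2}$ as the final goal.
- Choffrut and Pocovnicu [2] proved norm inflation for $s<-\frac76$.

Thus well-posedness was open for $-\frac76\le s<-\frac12$. For the classical cubic NLS the analogous question has a positive answer. Uniform continuity fails below $L^2$ [4], yet Harrop-Griffiths, Killip and Vişan [7] used integrability to prove well-posedness in the whole subcritical range, for both signs. For non-integrable defocusing variants of NLS, a priori bounds hold in that range [8].

We settle the question for (1.1), with the opposite answer.

**Theorem 1.** Let $s<-\frac12$. For every $u_0$ in a dense subset of $H^s(\mathbb R)$ there is a family $(u^\nu)_{\nu\in[0,1]}$ such that:

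1. $u^\nu\in C([0,1];H^s)\cap L^3_{\rm loc}([0,1]\times\mathbb R)$ solves (1.1) in distributions, and $u^\nu(0)=u_0$;
2. each $u^\nu$ is the limit in $C([0,1];H^s)$ of solutions of (1.1) with Schwartz data;
3. if $\nu\ne\nu'$, then $u^\nu$ and $u^{\nu'}$ differ on every interval $[0,T]$ with $T>0$.

**Corollary 2.** Let $s<-\frac12$ and $T>0$. On no nonempty open subset of $H^s$ does the solution map extend continuously from Schwartz data, even as a map into $\mathcal D'((0,T)\times\mathbb R)$. Hence, by [15], equation (1.1) is well-posed in $H^s$ if and only if $s\ge-\frac12$.

Indeed, a continuous extension would force $u^0=u^1$ on $(0,T)$.

For $s>-\frac34$ this ill-posedness coexists with the a priori bounds of [16], so it is not caused by norm inflation. Earlier non-uniqueness results for cubic NLS [3, 14] concern generalized solutions on the circle. Our solutions are limits of smooth solutions of the unforced equation. The proof uses the focusing sign, and we make no claim about the defocusing equation.

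**Strategy.** A packet of frequency $K$, length $K$ and amplitude $K^\varepsilon$ is small in $H^s$. By modulational instability [1], it amplifies a perturbation by any prescribed power of $K$ in time $O(K^{-2\varepsilon}\log K)$. We then let it collide with two auxiliary packets. A six-wave resonance copies the perturbation, with a loss $K^{-6}$, to a much lower frequency, where the next amplifier is waiting. Infinitely many such stages fit into a short time. We lose track of each amplifier after its collision, so we also prove that it no longer influences lower frequencies.

The picture of errors cascading from infinitely small scales goes back to Lorenz [12]. Lacunary data produce non-uniqueness for Navier–Stokes, by a different mechanism, in [5]. We also borrow wave-packet approximations [4, 15], high-order approximation of unstable solutions [6], multiphase geometric optics [9], short-time estimates [11, 16], and mass monotonicity [13].

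## 2. Notation and basic estimates

Put $D=-i\partial_x$ and
$$\mathcal L=i\partial_t-D^4,\quad F(u)=|u|^2u,\quad F'(u)z=2|u|^2z+u^2\bar z,\quad \mathcal E(u)=\mathcal Lu+F(u).$$
Time intervals $I$ have length at most $2$. A *$\delta$-solution* is a function $u\in C^1(I;H^\infty)$ with $\|\mathcal E(u)\|_{L^1L^2}\le\delta$. Mixed norms have time first unless indicated.

Fix an even $\varphi\in C_c^\infty$ supported in $[-2,2]$, with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$. Let $P_{\le R}=\varphi(D/R)$ and $P_{>R}=1-P_{\le R}$. We write $\|f\|_X=\|\hat f\|_{L^1}$ for the Wiener algebra norm.

Fix $0<\varepsilon\le10^{-3}$ with $s\le-\frac12-3\varepsilon$, and let $M=100/\varepsilon$. An integer $m\ge30$ depending only on $\varepsilon$ is chosen in §4.6. For a large parameter $K$ set
$$N=K^{1/M},\qquad K_+=K^M,\qquad A=K^\varepsilon=N^{100},\qquad \Delta=K^{-19/10}.$$
Constants may depend on $\varepsilon$, $m$ and orders of differentiation, but never on $K$. The symbol $\lessapprox$ also allows powers of $\log K$. *Negligible* means $O(K^{-j})$ for every $j$. For functions this refers to the $L^2_x$ norm, uniformly in time.

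Define $\|u\|_{S^\sigma}=\|u\|_{L^\infty H^\sigma}+\|\mathcal Lu\|_{L^1H^\sigma}$. For $R\ge1$,
$$\|u\|_{L^4L^\infty}+R\|P_{>R}u\|_{L^\infty_xL^2_t}\lesssim\|u\|_{S^{-1/2}}, \tag{2.1}$$
$$\|P_{>R}(u\bar v)\|_{L^2L^2}\lesssim R^{-1/2}\|u\|_{S^{-1/2}}\|v\|_{S^{-1/2}}. \tag{2.2}$$
By Duhamel's formula and Minkowski's inequality it suffices to consider free solutions. Then (2.1) follows from Bernstein's inequality and the known estimates [10, 15, 16]
$$\||D|^{1/2}e^{-itD^4}f\|_{L^4L^\infty}+\||D|^{3/2}e^{-itD^4}f\|_{L_x^\infty L_t^2}\lesssim\|f\|_2.$$
Estimate (2.2) follows from Plancherel's theorem. Indeed, on $|\xi-\eta|\ge R$ the map $(\xi,\eta)\mapsto(\xi-\eta,\xi^4-\eta^4)$ is injective, with Jacobian $4|\xi^3-\eta^3|\gtrsim R\langle\xi\rangle\langle\eta\rangle$.

We also use the mass inequality
$$\tfrac d{dt}\|w\|_2\le\|(\mathcal L+|u|^2)w\|_2 \tag{2.3}$$
and the following finite speed property.

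**(FS)** Fix compact intervals $\Xi\subset\operatorname{int}\Xi'$. Suppose $f$ has spectrum in $K\Xi$, is polynomially bounded in $L^2$, and is negligible outside a set $S$. Then $e^{-itD^4}f$ is negligible outside $S+\{4K^3\xi^3t:\xi\in\Xi'\}+[-1,1]$.

To see this, integrate by parts in the kernel $K\int\chi(\xi)e^{i(Kx\xi-K^4t\xi^4)}d\xi$, where $\chi=1$ on $\Xi$ and $\operatorname{supp}\chi\subset\operatorname{int}\Xi'$.

The next lemma keeps the sharp constant in the exponential growth rate.

**Lemma 3 (stability).** Let $u,U\in C^1([t_0,t_1];H^\infty)$ and $\Theta(t)=\int_t^{t_1}\|U\|_\infty^2$. Put
$$\delta=e^{\Theta(t_0)}\|(u-U)(t_0)\|_2+\int_{t_0}^{t_1}e^{\Theta(t)}\|\mathcal E(u)-\mathcal E(U)\|_2\,dt.$$
If $(1+\Theta(t_0))^2\delta$ is sufficiently small, then $\|u-U\|_{L^\infty L^2}\le3\delta$ and $\|u-U\|_{L^2L^\infty}\le1$.

*Proof.* Let $w=u-U$. The identity
$$\operatorname{Im}\big(\bar w(F(u)-F(U))\big)=\big(2\operatorname{Re}(U\bar w)+|w|^2\big)\operatorname{Im}(U\bar w)$$
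gives
$$\tfrac d{dt}\|w\|_2\le(\|U\|_\infty^2+\|U\|_\infty\|w\|_\infty)\|w\|_2+\|\mathcal E(u)-\mathcal E(U)\|_2.$$
On an initial interval where $\|w\|_{L^2L^\infty}\le(1+\Theta(t_0))^{-1/2}$, Gronwall's inequality yields $\|w\|_2\le3\delta$. Then $\|w\|_{L^2L^\infty}\lesssim\|w\|_{S^0}\lesssim(1+\Theta(t_0))\delta$, which closes the bootstrap. ∎

**Lemma 4 (a priori bounds).** Fix $\rho>0$ and let $P=P_{\le\rho K}$. Let $u$ be a $1$-solution on $[t_0,t_1]$ with $\|u(t_0)\|_2\lesssim K^{1/2}A$ and $\|Pu(t_0)\|_2\lesssim A$. Then, for every fixed $\chi\in C_c^\infty$,
$$\|u\|_{L^2L^\infty}\lesssim A^2,\qquad\|u\|_{S^{-1/2}}\lesssim A^5,\qquad\|[\chi(D/K),|u|^2]u\|_{L^1L^2}\lesssim K^{-1/7}.$$

*Proof.* Work on an initial interval where $\|[P,|u|^2]u\|_{L^1L^2}\le1$. By (2.3), $\|u\|_2\lesssim K^{1/2}A$ and $\|Pu\|_2\lesssim A$ there. On any subinterval $I'$,
$$\|u\|_{S^{-1/2}}\lesssim K^{-1/2}\|u\|_{S^0}+\|Pu\|_{S^0}\lesssim A(1+\|u\|_{L^2L^\infty}^2).$$
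If $\|u\|_{L^2(I';L^\infty)}=1$, then (2.1) gives $1\lesssim|I'|^{1/4}A$. There are therefore $O(A^4)$ disjoint such intervals, and the first two bounds follow.

Split $|u|^2$ at frequency $K^{1/3}$. For the low part use $\|[\chi(D/K),f]\|_{L^2\to L^2}\lesssim K^{-1}\|f'\|_\infty$. For the high part use (2.2). The commutator is bounded by
$$K^{-2/3}A^4\cdot K^{1/2}A+K^{-1/6}A^{10}\cdot A^2\lesssim K^{-1/7}.$$
This also closes the bootstrap. ∎

## 3. Outgoing waves decouple

The following result needs no stability of the high-frequency packets.

**Proposition 5.** Fix a finite set $\mathcal B\subset\mathbb R$ containing $0$, and $\rho>0$ with $4\rho\le|\beta|$ for all nonzero $\beta\in\mathcal B$. Let $P=P_{\le\rho K}$ and $\delta=K^{-d}$ with $d\ge1$ fixed. Let $u$ be a $\delta$-solution on $[\Delta,t_1]$ with
$$u(\Delta)=\sum_{\beta\in\mathcal B}f_\beta+O_{L^2}(\delta),\qquad\|f_\beta\|_2\lesssim K^{1/2}A,\qquad\|f_0\|_2\lesssim A.$$
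Assume that $f_\beta$ has spectrum in $|\xi-\beta K|\le K^{1/2}$ and is negligible outside $|x-4\beta^3K^3\Delta|\le K^{21/20}$. Then $Pu$ is a $K\delta$-solution on $[\Delta,t_1]$ for large $K$.

*Proof.* Let $\Lambda$ be large, depending only on $\mathcal B$. For $0<r\le1$ define bands and cones
$$\Xi_\beta(r)=\{|\xi-\beta K|\le rK\},\qquad C_\beta(r)=\{|x-4\beta^3K^3t|\le\Lambda rK^3t\}.$$
Call a function *$(\beta,r)$-localized* if it is polynomially bounded in $L^\infty L^2$, has spectrum in $\Xi_\beta(r)$, and is negligible outside $C_\beta(r)$. Since $K^3\Delta=K^{11/10}$, (FS) gives:

$(*)$ If $f$ is $(\beta,r)$-localized, the solution of $\mathcal Lw=f$, $w(\Delta)=f_\beta$ is $(\beta,2r)$-localized.

Fix $r$ small in terms of $\mathcal B,\rho,d$. Then all bands and cones used below are disjoint for distinct $\beta$, and the symbol of $P$ is $1$ on the bands with $\beta=0$ and vanishes on the others.

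*Step 1: rough localization.* Put
$$u_\beta=\varphi\Big(\frac{2(D-\beta K)}{rK}\Big)u,\qquad\chi_\beta=\varphi\Big(\frac{x-4\beta^3K^3t}{\Lambda rK^3t}\Big),\qquad u^*=\sum_\beta\chi_\beta u_\beta.$$
We claim that
$$\|u-u^*\|_{L^\infty L^2}\lesssim K^{-1/7}. \tag{3.1}$$
By Lemma 4, $\|(\mathcal L+|u|^2)u_\beta\|_{L^1L^2}\lesssim K^{-1/7}$. So (2.3) gives $\|u-\sum u_\beta\|_2\lesssim K^{-1/7}$.

For $w=u_\beta$ we have
$$\partial_t|w|^2+\partial_x\mathcal J=2\operatorname{Im}\big(\bar w(\mathcal L+|u|^2)w\big),\qquad\mathcal J=2\operatorname{Re}(\bar wD^3w+\overline{Dw}\,D^2w).$$
On functions with spectrum in $\Xi_\beta(r)$, the operator $D-\beta K$ is convolution with a kernel bounded by $C(rK)^2\langle rKx\rangle^{-20}$. It therefore has norm $O(rK)$ in $L^2(\omega\,dx)$ for $\omega=\langle x-x_0\rangle^{-10}$, uniformly in $x_0$. For $\Lambda$ large this implies
$$\Big|\int\omega\,(\mathcal J-4\beta^3K^3|w|^2)\Big|\le\Lambda rK^3\int\omega|w|^2.$$
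Let $\Omega(t,x)$ be the integral of $\langle\cdot\rangle^{-10}$ from $-\infty$ to $x-(4\beta^3+\Lambda r)K^3t$. Then
$$\tfrac d{dt}\|\Omega^{1/2}w\|_2\lesssim\|(\mathcal L+|u|^2)w\|_2,$$
and $\|\Omega^{1/2}w\|_2\lesssim K^{-1}$ at $t=\Delta$. Hence $w$ is $O_{L^2}(K^{-1/7})$ to the right of $C_\beta(r)$. The left side is symmetric, and (3.1) follows.

*Step 2: iteration.* Let $r_j=8\cdot6^jr$. For $0\le j\le\lceil10d\rceil$ we construct a decomposition
$$u=\sum_\beta w_\beta+z,\qquad w_\beta\text{ is }(\beta,r_j)\text{-localized},\qquad\|z\|_{S^0}\lesssim K^{-\frac18-\frac j{10}}+\delta. \tag{3.2}$$
Up to negligible errors, multiplication by a power of $\chi_\beta$ enlarges spectra by at most $1$. By (3.1),
$$F(u)=\sum_\beta\chi_\beta^3F(u_\beta)+O_{L^1L^2}(A^4K^{-1/7}).$$
The summands are $(\beta,4r)$-localized up to negligible errors. So $(*)$ gives (3.2) for $j=0$.

Assume (3.2) for some $j$. Write
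$$F(u)=F(u-z)+F'(u)z+O(|u||z|^2+|z|^3).$$
The first term is $\sum F(w_\beta)$ up to a negligible error. The last is $O_{L^1L^2}(A^2K^{-1/8}\|z\|_{S^0})$. By (3.1), replacing $F'(u)z$ by $\sum\chi_\beta^2F'(u_\beta)z$ costs $O_{L^1L^2}(A^2K^{-1/7}\|z\|_{S^0})$.

Let $z_\beta=\varphi((D-\beta K)/(3rK))z$. The spectra of $u_\beta$ and $z-z_\beta$ are separated by $2rK$. So (2.2) gives
$$\|F'(u_\beta)(z-z_\beta)\|_{L^1L^2}\lesssim A^7K^{-1/2}\|z\|_{S^0}.$$
Consequently
$$\mathcal Lu=-\sum_\beta\big(F(w_\beta)+\chi_\beta^2F'(u_\beta)z_\beta\big)+O_{L^1L^2}\big(K^{-1/10}\|z\|_{S^0}+\delta\big).$$
The summands are $(\beta,3r_j)$-localized up to negligible errors. Now $(*)$ gives (3.2) for $j+1$.

*Step 3: conclusion.* At the last step $\|z\|_{S^0}\lesssim\delta$ and $Pu=w_0+Pz$. Both $PF(u)$ and $F(Pu)$ equal $F(w_0)+O_{L^1L^2}(A^4\delta)$. Since $\mathcal E(Pu)=P\mathcal E(u)+F(Pu)-PF(u)$, the result follows. ∎

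## 4. One stage of the cascade

Call $g$ *$K$-admissible* if $g=P_{\le K^2}f$ for some $f$ supported in $[-K^4,K^4]$ with $\|f\|_2\le K^{1/2+2\varepsilon}$. Such a $g$ is Schwartz.

Put $\xi^*(K)=K+K^{\varepsilon-1}/\sqrt6$. Let $\Sigma_K(g,\nu)$ be the set of functions $g+e^{i\xi^*(K)x}h+r$ with
$$|h(0)|=\nu K_+^{-m},\quad\|h\|_2\le K_+^{1-m},\quad\|h'\|_2\le K_+^{-m-2/5},\quad\|r\|_2\le K_+^{-m-1/3}.$$
These functions carry a signal of strength $\nu$ over the background $g$. In the definition of $\Sigma_N$, the role of $K_+$ is played by $N^M=K$.

**Proposition 6.** There is $\rho>0$ such that the following holds for all large $K$, with $P=P_{\le\rho K}$ and a time $\tau=\tau(K)\sim A^{-2}\log K$.

For every $N$-admissible $g$ there is a $K$-admissible $g_+$ with $\|Pg_+-g\|_2\le A^{-1}$ and the following property. Let $u$ be a $K_+^{-m-1}$-solution on $I=[-\tau,t_1]$, where $t_1>\Delta$. Suppose $u(-\tau)\in\Sigma_K(g_+,\nu)$ with $0\le\nu\le2$. Then:

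- **(a)** $Pu$ is a $K^{-m-1}$-solution on $[\Delta,t_1]$;
- **(b)** $Pu(\Delta)\in\Sigma_N(g,\nu')$ for some $\nu'$ with $|\nu'-\nu|\le A^{-1/3}$;
- **(c)** $\|Pu(t)-g\|_2\le A^{-1}$ for $-\tau\le t\le\Delta$;
- **(d)** $\int_I\int_{|x|\le R}|u-\mathbf 1_{t\ge\Delta}Pu|^3\,dx\,dt\lesssim RA^{-1/2}$ for $R\ge1$.

The proof occupies this section. All constants are uniform in $g$, $\nu$ and $u$.

### 4.1 The resonance

Let $a$ be the real root of $(a+\frac12)^4-a^4=\frac12$, and let $b=a+\frac12$. Then $\frac13<a<0.35$ and
$$1+2a-2b=0,\qquad1+2a^4-2b^4=0.$$
The number $w=4a+1$ solves $w^3+w=16$, which has no integer root. So $a$ is irrational.

For $n=(n_0,n')\in\mathbb Z\times\mathbb Z^3$, with $n'=(n_1,n_2,n_3)$, put
$$\beta_n=n_1+an_2+bn_3,\qquad d_{n'}=\beta_n^4-n_1-a^4n_2-b^4n_3.$$
Call $n$ *basic* if $n'\in\{\mathbf e_0,\mathbf e_1,\mathbf e_2,\mathbf e_3\}$, where $\mathbf e_0=0$ and the others are the unit vectors of $\mathbb Z^3$. Let $\mathcal T$ consist of the $n$ with $n'=\mathbf e_j-\mathbf e_k+\mathbf e_l$ and $k\notin\{j,l\}$. These modes are not basic. For them $d_{n'}\ne0$, because $d_{n'}$ is a second difference of the strictly convex function $\xi^4$ with nonzero steps.

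The relevant six-wave coefficient is
$$\Gamma=\frac2{d_{(0,2,-1)}}+\frac4{d_{(1,1,-1)}}+\frac1{d_{(-1,0,2)}}+\frac2{d_{(0,-1,2)}}. \tag{4.1}$$
Its denominators are, in order,
$$\tfrac12+(\tfrac12-a)^4-a^4\in(0,\tfrac12),\qquad-\tfrac7{16},\qquad14a^4<0.2101,\qquad4a+6a^2+4a^3<2.31.$$
Hence $\Gamma>4-\frac{64}7+4.75+0.86>0$.

For the dispersion $\xi^2$ the same computation gives $a=\frac14$ and $\Gamma=4-16+8+4=0$. This is expected from integrability [17] and is consistent with [7].

Define $\gamma$, $L$, $\tau$, $q$ and $J$ by
$$\gamma=\Gamma\int\varphi(16a^3\sigma)^2\varphi(16b^3\sigma)^2\,d\sigma,\qquad\tfrac12\gamma e^L=K^6(K_+/K)^m,$$
$$\tau=L/A^2,\qquad q=A/\sqrt6,\qquad J=\lceil2Mm\rceil.$$
Let $\xi_1=K$. Since $a^3\ne b^3$, the inverse function theorem gives $\xi_2=aK+O(N)$ and $\xi_3=bK+O(N)$ with
$$K+q/K+2\xi_2-2\xi_3=\xi^*(N),\qquad K^4+4K^2q+2\xi_2^4-2\xi_3^4=0.$$
For $j=1,2,3$ set $\theta_j=\xi_jx-\xi_j^4t$ and $y_j=(x-4\xi_j^3t)/K$. Set also $\theta_0=qy_1$.

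Write $n\cdot\theta=\xi_nx-\omega_nt$. Then
$$\xi_n=K\beta_n+O(N),\qquad\xi_n^4-\omega_n=K^4d_{n'}+O(K^3N).$$
The mode $\mu=(1,1,2,-2)$ satisfies $\mu\cdot\theta=\xi^*(N)x$. By irrationality of $a$,
$$\beta_n=0\ \Longrightarrow\ n'=j(1,2,-2)\text{ for some }j\in\mathbb Z,\text{ and }\omega_n=4(n_0-j)K^2q. \tag{4.2}$$

### 4.2 Three packets and a growing signal

For $W_j=e^{i\theta_j}\psi_j(t,y_j)$, equation (1.1) becomes
$$i\partial_t\psi_j=p_j(D_y)\psi_j-F(\psi_j),\qquad p_j(\zeta)=6\xi_j^2K^{-2}\zeta^2+4\xi_jK^{-3}\zeta^3+K^{-4}\zeta^4.$$
Take $\phi_1=\varphi$ and $\phi_2=\phi_3=A^{-1}\varphi(4\,\cdot)$. Put $\sigma=A^2t$ and $\psi_j=Ae^{i\sigma\phi_j^2}(\phi_j+r)$. Then
$$i\partial_\sigma r+2\phi_j^2\operatorname{Re}r=A^{-2}e^{-i\sigma\phi_j^2}p_j(D_y)\big[e^{i\sigma\phi_j^2}(\phi_j+r)\big]-\phi_j(r^2+2|r|^2)-F(r).$$

Solve this formally as $r=\sum_{k\ge1}A^{-2k}r_k$ with $r_k(0)=0$. Each $r_k$ is found by two integrations in $\sigma$, first for its real part and then for its imaginary part. It is a polynomial in $\sigma$ whose coefficients are uniformly smooth and supported in $\operatorname{supp}\phi_j$.

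Truncating at a high fixed order gives functions $\psi_j$ supported in $\operatorname{supp}\phi_j$ such that, on $[-\tau,\Delta]$,
$$\big|(A^{-2}\partial_t)^k\partial_y^l\big(\psi_j-A\phi_je^{iA^2\phi_j^2t}\big)\big|\lessapprox A^{-1},\qquad\|\mathcal E(W_j)\|_2\le K^{-J}. \tag{4.3}$$

Given $\vartheta\in\mathbb R$, let $\alpha_\pm(t,y)$ solve
$$i\partial_t\alpha_\pm=p_1(D_y\pm q)\alpha_\pm-2|\psi_1|^2\alpha_\pm-\psi_1^2\bar\alpha_\mp,$$
$$\alpha_+(-\tau)=2e^{-L+i\vartheta}\varphi(y/3),\qquad\alpha_-(-\tau)=0.$$
Then $Z=\sum_\pm e^{i(\theta_1\pm\theta_0)}\alpha_\pm(t,y_1)$ satisfies $\mathcal LZ+F'(W_1)Z=0$.

The $L^2$ growth rate of this system is at most $\|\psi_1\|_\infty^2\le A^2+A$. Commuting with $\partial_y$ produces terms with fewer derivatives and coefficients $\lessapprox A^2$. Commuting with $y$ produces terms with fewer weights and coefficients $O(A)$. Since $A^2\tau=L\lesssim\log K$, induction on derivatives and then on weights gives
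$$\|y^k\partial_y^l\alpha_\pm(t)\|_2\lessapprox e^{A^2t},\qquad-\tau\le t\le\Delta. \tag{4.4}$$
By the equation, each time derivative costs a further factor $A^2$.

The operator $p_1(D_y\pm q)-A^2$ has coefficients $O(A)$. For $|y|\le1$, (4.3) and (4.4) therefore show that $\tilde\alpha_\pm=e^{-iA^2t}\alpha_\pm$ satisfy
$$\big|i\partial_t\tilde\alpha_\pm+A^2\overline{\tilde\alpha_\mp}\big|\lessapprox Ae^{A^2t}.$$
Without the error, the solution would be $\tilde\alpha_+(t)=\tilde\alpha_+(-\tau)\cosh(A^2(t+\tau))$. Variation of constants gives, for a real constant $\vartheta'$,
$$\alpha_+(t,y)=e^{i\vartheta'}+O(A^{-1/2})\qquad(|t|\le\Delta,\ |y|\le1). \tag{4.5}$$

### 4.3 The collision

Let $0\le\kappa\le1$ and work on $|t|\le\Delta$. An *expansion* is a sum $V=\sum V_n(t,x)e^{in\cdot\theta}$ over a finite set of modes independent of $K$. Expansions are multiplied and conjugated formally. The operator $\mathcal L$ acts on mode $n$ as $i\partial_t-\Phi_n(D)$, where $\Phi_n(D)=(D+\xi_n)^4-\omega_n$.

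Put $c_n=4\beta_n^3K^3$. Write $V=\mathcal O(B)$ if, for all $j,k,l\ge0$,
$$\sup_t\Big\|\Big(\frac{x-c_nt}K\Big)^j(K^{-2}\partial_t)^k(A^{-1}D)^lV_n\Big\|_X\lesssim_{j,k,l}B\kappa^{|n_0|},$$
with the convention $0^0=1$. This implies $\|V_n\|_2\lesssim K^{1/2}B\kappa^{|n_0|}$.

For expansions, *negligible* means $\mathcal O(K^{-j})$ for all $j$. Call an expansion *quiet* if its modes $n\ne0$ are negligible for $t\le-\Delta/2$. All sizes $B$ below lie between two fixed powers of $K$.

**Lemma 7.**

1. If $V,V',V''$ are $\mathcal O(B),\mathcal O(B'),\mathcal O(B'')$, then $V\overline{V'}V''=\mathcal O(BB'B'')$. A product of three modes whose $\beta_n$ are not all equal is negligible for $|t|\ge\Delta/2$.
2. Let $f=\mathcal O(B)$ be quiet. Solve $\mathcal LY=f$ mode by mode, with
$$Y_0(\Delta)=0,\qquad Y_n(-\Delta)=0\quad(n\ne0). \tag{4.6}$$
Then $Y$ is quiet and $Y=\mathcal O(\Delta B)$.

*Proof.* (1) Use the Leibniz rule and the algebra property of $X$. If the three values of $\beta_n$ agree, the output has the same weight as the inputs. Otherwise both $x/K$ and $K^2t$ are fixed linear combinations of two input weights. This controls the output weight. It also gives the last assertion, since $K^2\Delta=K^{1/10}$.

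(2) The propagator is an isometry on $X$. The commutator of $i\partial_t-\Phi_n(D)$ with $(x-c_nt)/K$ is $i(\Phi_n'(D)-c_n)/K$. This is a polynomial in $A^{-1}D$ with coefficients $O(KA)$, and $KA\Delta\le1$. Induction on $j$ proves the bounds for $k=0$.

For $n\ne0$, apply the same argument to $\partial_t^kY_n$. Its value at $-\Delta$ is negligible by the equation and quietness. Restricting the argument to $t\le-\Delta/2$ shows that $Y$ is quiet. For $n=0$, use $\partial_tY_0=-i(D^4Y_0+f_0)$ and $K^{-2}\le\Delta$. ∎

Put
$$V^0=e^{-i(t-\Delta)D^4}g+W_1+\kappa Z+W_2+W_3.$$
The first term is assigned to mode $0$ and is $\mathcal O(N^2)$ by admissibility. By (4.3) and (4.4), $V^0=\mathcal O(A)$. All its modes are basic. Define
$$\mathcal N(Y)=F(V^0+Y)-F(W_1+\kappa Z)-F(W_2)-F(W_3).$$
By Lemma 7(1), $\mathcal N(Y)$ is quiet whenever $Y=\mathcal O(A)$ is quiet.

Starting from $Y^0=0$, solve $\mathcal LY^{j+1}=-\mathcal N(Y^j)$ with the conditions (4.6). Lemma 7 gives $Y^{j+1}-Y^j=\mathcal O(A(\Delta A^2)^{j+1})$. Set $Y=Y^{J+1}$ and $V=V^0+Y$. Then
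$$Y=\mathcal O(\Delta A^3),\qquad E:=\mathcal LY+\mathcal N(Y)=\mathcal O(K^{-J}),$$
and both are quiet. In particular,
$$\|Y\|_2\le K^{-1},\qquad\|\mathcal E(V)\|_2\lesssim K^{1-J}+K\kappa^2. \tag{4.7}$$
For every mode with $n'\notin\{\mathbf e_1,\mathbf e_2,\mathbf e_3\}$ we have
$$(i\partial_t-\Phi_n(D))V_n=-F(V)_n+E_n. \tag{4.8}$$

The function $Y_0(-\Delta)$ is a polynomial in $\kappa$ of bounded degree, bounded in $L^2$ for $\kappa\in[0,1]$. Its linear term vanishes, because terms linear in $\kappa$ have $n_0=\pm1$. Hence
$$\|V_0(-\Delta)-v_*\|_2\lesssim\kappa^2,\qquad v_*:=V_0(-\Delta)\big|_{\kappa=0}. \tag{4.9}$$
The function $v_*$ depends only on $g$ and $K$.

Let $\mathcal B$ be the set of values $\beta_n$ over the modes of $V$, and fix $\rho$ as in Proposition 5. Up to a negligible error, $V_ne^{in\cdot\theta}$ has spectrum in $|\xi-\beta_nK|\le K^{1/2}$. So $P$ selects the modes with $\beta_n=0$.

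### 4.4 The transmitted signal

**Lemma 8.** If $\kappa\lesssim K^{6-m}$, then
$$PV(\Delta)=g+e^{i\xi^*(N)x}h+O_{L^2}(K^{-m-3/8}),$$
where $|h(0)|=\gamma\kappa K^{-6}(1+O(A^{-1/2}))$ and $\|h\|_2+K\|h'\|_2\lessapprox K^{1/2-m}$.

*Proof.* *Step 1: nonresonant low modes.* Consider the modes with $\beta_n=0$ and $n\notin\mathbb Z\mu$. By (4.2), $|\omega_n|\gtrsim K^2A$. Suppose they are all $\mathcal O(B)$ on $[\Delta/2,\Delta]$.

On this interval, every non-negligible product contributing to $F(V)_n$ has three factors with $\beta=0$. At least one of them lies outside $\mathbb Z\mu$. Hence (4.8) gives
$$\omega_nV_n=-i\partial_tV_n+(D+\xi_n)^4V_n-F(V)_n+E_n=\mathcal O(K^2B+K^{-J}).$$
So $B$ can be replaced by $B/A+K^{-J}$. After finitely many repetitions, these modes are $\mathcal O(K^{-J})$ on $[\Delta/2,\Delta]$.

By (4.6), $V_0(\Delta)=g$. The modes $j\mu$ with $|j|\ge2$ are $O_{L^2}(K\kappa^2)$. It remains to compute $V_{\pm\mu}$.

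*Step 2: non-basic modes.* Split $V=V^\flat+V^\sharp$ into basic and non-basic modes. The non-basic modes of $F(V^\flat)$ lie in $\mathcal T$. Suppose $V^\sharp=\mathcal O(B)$ on $[-\Delta,\Delta]$, with $K^{-4}\le B\le1$.

For $n\in\mathcal T$, dividing (4.8) by $K^4d_{n'}$ gives
$$V_n=K^{-4}d_{n'}^{-1}F(V^\flat)_n+\mathcal O(K^{-1}AB).$$
For the other non-basic modes, Lemma 7(2) gives $V_n=\mathcal O(\Delta A^2B)$. Iterating from $B=1$, we reach $B=K^{-4}A^3$. Since $V^\flat-V^0=\mathcal O(\Delta A^3)$, it follows that
$$V^\sharp=Q+\mathcal O(K^{-5}A^4),\qquad Q=K^{-4}\sum_{n\in\mathcal T}d_{n'}^{-1}F(V^0)_ne^{in\cdot\theta}.$$
The expansion $F(V^\flat)$ has no modes $\pm\mu$. Therefore
$$F(V)_{\pm\mu}=(F'(V^0)Q)_{\pm\mu}+\mathcal O(K^{-5}A^6).$$

*Step 3: the coefficient.* Each monomial in $F'(V^0)Q$ has three unconjugated and two conjugated basic factors. The mode $-\mu$ would need three conjugated factors, so it does not occur. The mode $\mu$ arises only from $\kappa\alpha_+\psi_2^2\bar\psi_3^{\,2}$.

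In $2|V^0|^2Q$ this monomial comes from the modes of $Q$ with $n'=(0,2,-1)$ and $(1,1,-1)$, with multiplicities $2$ and $4$. In $(V^0)^2\bar Q$ it comes from $n'=(-1,0,2)$ and $(0,-1,2)$, with multiplicities $1$ and $2$. By (4.1),
$$(F'(V^0)Q)_\mu=\Gamma\kappa K^{-4}\alpha_+\psi_2^2\bar\psi_3^{\,2}.$$

Now integrate (4.8), using $\Phi_{\pm\mu}(D)=(D\pm\xi^*(N))^4$. Replacing the propagator by the identity costs $O_{L^2}(\kappa\Delta^2K^{-7/2}A^9)$. The total errors are thus
$$O_{L^2}(\kappa K^{1/2}\Delta K^{-5}A^6)=O_{L^2}(K^{-m-3/8}).$$
Up to these errors, $V_{-\mu}(\Delta)=0$ and $V_\mu(\Delta)=h$, where
$$h(x)=i\Gamma\kappa K^{-4}\int_{-\Delta}^\Delta\alpha_+(t,y_1)\,\psi_2(t,y_2)^2\,\overline{\psi_3(t,y_3)}^{\,2}\,dt.$$

The integrand is supported where $|y_2|,|y_3|\le\frac12$. There $|t|\lesssim K^{-2}$ and $|x|\lesssim K$, which gives the bounds on $h$ and $h'$. At $x=0$, the condition $|y_3|\le\frac12$ forces $|y_1|\le1$, since $b^3>\frac12$. The formula for $|h(0)|$ follows from (4.3), (4.5) and the substitution $\sigma=K^2t$. ∎

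### 4.5 The new background

Let $v$ solve (1.1) on $[-\tau,-\Delta]$ with $v(-\Delta)=v_*$. Then
$$\|(x/K)^j(A^{-1}D)^lv\|_X\lesssim N^2. \tag{4.10}$$
Indeed, this holds at $t=-\Delta$. It propagates for $j=0$ because $\tau N^4\ll1$. The weights follow by induction, as in Lemma 7, because $\tau A^3\ll K$.

Duhamel's formula, (4.7) and $\|D^4g\|_2\lesssim N^9$ also give
$$\|v(t)-g\|_2\lesssim K^{-1}+\tau N^9=o(A^{-1}). \tag{4.11}$$

Put $G=v+W_2+W_3$ and $U=W_1+G$. For $t\le-\Delta$, the supports of the $W_j$ are at distance $\gtrsim K^{11/10}$ from each other and from the origin. So (4.3) and (4.10) give $\|\mathcal E(U)\|_2\lesssim K^{-J}$. Define
$$g_+=P_{\le K^2}\big(\mathbf 1_{|x|\le K^4}U(-\tau)\big).$$
Since $\|U\|_2\lesssim K^{1/2}A$, this function is $K$-admissible. The difference $g_+-U(-\tau)$ is negligible, as are the functions $PW_j$. Since $Pg=g$, (4.11) gives $\|Pg_+-g\|_2\le A^{-1}$.

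### 4.6 Amplification

Let $u$ be as in Proposition 6, and let $h_+$ be the function $h$ in the decomposition of $u(-\tau)\in\Sigma_K(g_+,\nu)$. Choose
$$\kappa=\tfrac12e^L|h_+(0)|=\nu K^{6-m}/\gamma, \tag{4.12}$$
and choose $\vartheta$ so that $\kappa Z(-\tau)=h_+(0)e^{i\xi^*(K)x}\varphi(y_1/3)$.

The rest of the incoming signal lies outside the amplifier. Let $z_0$ be the free solution with
$$z_0(-\tau)=e^{i\xi^*(K)x}(1-\varphi(y_1/3))P_{\le1/K}h_+.$$
We have $|h_+(x)-h_+(0)|\le|x|^{1/2}\|h_+'\|_2$ and $\|P_{>1/K}h_+\|_2\le K\|h_+'\|_2$. Therefore
$$\|(u-U-\kappa Z-z_0)(-\tau)\|_2\lesssim K^2\|h_+'\|_2+K_+^{-m-1/3}\lesssim K_+^{-m-1/3}.$$

Define $z_{j+1}$ by $\mathcal Lz_{j+1}=-F'(G)z_j$ and $z_{j+1}(-\tau)=0$. Since $\|G\|_X\lesssim N^2$ and $\tau N^4\le A^{-1}$,
$$\|z_j\|_2+\|z_j\|_X\lesssim A^{-j}K_+^{1-m}.$$
Put $j_0=\lceil2M/\varepsilon\rceil$ and $z=\sum_{j\le j_0}z_j$. Then $\|(\mathcal L+F'(G))z\|_2\lesssim N^4K_+^{-m-1}$.

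**Claim.** There is $c>0$, depending only on $\varepsilon$, such that $z$ is negligible on $\operatorname{supp}W_1$ for $0\le t+\tau\le c\tau$.

*Proof.* In the variable $y_1$, the envelope of $z_0$ evolves, up to a phase, by $\exp(-i(t+\tau)[p_1(D_y+q)-p_1(q)])$. Its initial value is bounded in every Sobolev space and vanishes on $[-3,3]$. The exponent is a differential operator with coefficients $O(L/A)$. Taylor's formula in time shows that the envelope is negligible on $[-2,2]$.

For $1\le j\le j_0$, the source $F'(G)z_{j-1}$ is negligible on $x<-3K^3\tau$, because $4b^3<3$. Up to a negligible error, its spectrum lies in $|\xi|\le(4j_0+2)K$. On the other hand, $W_1$ is supported in $x<-\frac72K^3\tau$ when $t+\tau\le\tau/10$. So (FS) proves the claim, with $c$ depending only on $j_0$. ∎

We now fix $m\ge\max(30,4/c)$. Since $e^L\ge K_+^{m/2}$, we have $e^{-cL}\le K_+^{-2}$.

Apply Lemma 3 on $[-\tau,-\Delta]$ to $u$ and $\tilde U=U+\kappa Z+z$. We have $\|\tilde U\|_\infty\le A+1$, so $e^{\Theta(t)}\lesssim e^{-A^2t}\le e^L$. The residual $\mathcal E(\tilde U)$ has the following parts.

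- The terms $\mathcal E(U)$ and $(\mathcal L+F'(G))z$ are $O_{L^2}(K_+^{-m-1/3})$.
- The term $\kappa(F'(U)-F'(W_1))Z$ is negligible, by (4.4) and (4.10).
- The term $(F'(U)-F'(G))z$ is negligible for $t+\tau\le c\tau$ by the Claim. Afterwards it is $O_{L^2}(A^2K_+^{1-m})$.
- The terms at least quadratic in $\kappa Z+z$ are $O_{L^2}(K\kappa^2e^{2A^2t}+K_+^{-m-1})$.

Since $e^LK_+^{-m}\sim K^{6-m}$, the quantity $\delta$ in Lemma 3 satisfies
$$\delta\lesssim e^LK_+^{-m-1/3}+e^{(1-c)L}A^2K_+^{1-m}+K\kappa^2\lesssim K^{-m-10}.$$
Thus $\|u-\tilde U\|_2\lesssim K^{-m-10}$ on $[-\tau,-\Delta]$.

### 4.7 End of the proof of Proposition 6

By (4.6), (4.9) and the bound on $z$, we have $u(-\Delta)=V(-\Delta)+O_{L^2}(K^{-m-10})$. On $[-\Delta,\Delta]$ we have $\int\|V\|_\infty^2\,dt\le1$. Lemma 3 and (4.7) therefore give
$$\|u-V\|_2\lesssim K^{-m-10}\qquad(|t|\le\Delta).$$

For (a), group the modes of $V(\Delta)$ by the value of $\beta_n$ and remove their negligible frequency tails. Proposition 5 then applies with $\delta=K^{-m-9}$.

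Part (b) follows from Lemma 8 and (4.12). Part (c) follows from (4.11) for $t\le-\Delta$, and from (4.7) and the form of $V^0$ for $|t|\le\Delta$.

For (d), let $w=(1-P)u$. Lemma 4 applies on all of $I$, so (2.1) gives
$$\int_I\int_{|x|\le R}|w|^3\lesssim R\|w\|_{L^4L^\infty}^2\|w\|_{L_x^\infty L_t^2}\lesssim RK^{-1}A^{15}.$$
On $[-\tau,\Delta]$, our two applications of Lemma 3 give $\|u\|_{L^2L^\infty}^2\lesssim L$. By (c),
$$\int_{-\tau}^\Delta\int|Pu|^3\lesssim N^2\tau^{1/2}L^{1/2}\lesssim A^{-1/2}.$$
This proves (d). ∎

## 5. Proof of Theorem 1

**The datum.** Let $f\in C_c^\infty$. Take $N_0$ large and set
$$N_{k+1}=N_k^M,\qquad P_k=P_{\le\rho N_{k+1}},\qquad g_0=P_{\le N_0^2}f.$$
Then $g_0$ is $N_0$-admissible, and $P_kP_j=P_k$ for $j>k$. Proposition 6 with $K=N_k$ produces $g_k$ from $g_{k-1}$, with
$$\|P_{k-1}g_k-g_{k-1}\|_2\le N_k^{-\varepsilon}. \tag{5.1}$$
Also $\|(1-P_{k-1})g_k\|_{H^s}\lesssim N_k^{s+1/2+2\varepsilon}\le N_k^{-\varepsilon}$. Hence $g_k$ converges in $H^s$ to some $u_0$. As $N_0\to\infty$ we have $u_0\to f$ in $H^s$, so the data obtained in this way are dense.

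**Smooth approximations.** Put $T_k=\sum_{j>k}(\tau(N_j)+N_j^{-19/10})$. Then $T_k\downarrow0$, and $T_0<1$ for $N_0$ large.

Fix $\nu\in[0,1]$. Let $u_n$ be the global smooth solution of (1.1), given by [15], with Schwartz datum
$$u_n(T_n)=g_n+\nu N_{n+1}^{-m}e^{i\xi^*(N_n)x}\varphi(x/N_{n+1})\in\Sigma_{N_n}(g_n,\nu).$$
We consider $u_n$ on $[T_n,2]$ and extend it to $[0,T_n]$ as a constant in time. Note that $u_n(0)\to u_0$ in $H^s$.

Apply Proposition 6, translated in time, to $u_n$, then to $P_{n-1}u_n$, and so on. For every $k<n$, the function $P_ku_n$ is an $N_{k+1}^{-m-1}$-solution on $[T_k,2]$, and
$$P_ku_n(T_k)\in\Sigma_{N_k}(g_k,\nu_{n,k}),\qquad|\nu_{n,k}-\nu|\le2N_{k+1}^{-\varepsilon/3}. \tag{5.2}$$
In particular, the strengths stay below $2$. Part (c) and (5.1) give
$$\|P_ku_n(t)-g_k\|_2\lesssim N_{k+1}^{-\varepsilon}\qquad(0\le t\le T_k). \tag{5.3}$$

**Compactness.** By (5.3) and (2.3), $\|P_ku_n\|_2\lesssim N_k^{1/2+2\varepsilon}$ on $[0,2]$. Likewise $\|u_n\|_2\lesssim N_n^{1/2+2\varepsilon}$. Summing the pieces $(1-P_{j-1})P_ju_n$ for $k<j<n$, together with $(1-P_{n-1})u_n$, gives
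$$\|(1-P_k)u_n\|_{L^\infty H^s}\lesssim N_{k+1}^{-\varepsilon}\qquad(k<n). \tag{5.4}$$

For fixed $k$, the functions $w=P_ku_n$ are bounded in every Sobolev space, uniformly in $n$. Use (5.3) up to time $T_k$. After that time, use the equation for $w$ and apply (2.3) to $(1-\varphi(x/R))w$. For $t,t'\in[0,2]$ and $R\ge1$ this gives
$$\|w(t)-w(t')\|_2+\|w(t)\|_{L^2(|x|>2R)}\le C_k\big(|t-t'|+R^{-1}\big)+CN_{k+1}^{-\varepsilon}.$$
Since $k$ is arbitrary, this and (5.4) show that $(u_n)$ is equicontinuous and pointwise precompact in $H^s$. By the Arzelà–Ascoli theorem, a subsequence converges in $C([0,2];H^s)$ to a limit $u^\nu$ with $u^\nu(0)=u_0$.

The translates $u_n(\cdot+T_n)$ are solutions with Schwartz data. Along the subsequence they converge to $u^\nu$ in $C([0,1];H^s)$. This proves assertion 2.

**The equation.** Summing (d) over the stages gives
$$\|\mathbf 1_{t\ge T_n}u_n-\mathbf 1_{t\ge T_k}P_ku_n\|_{L^3([0,2]\times[-R,R])}\lesssim R^{1/3}N_{k+1}^{-\varepsilon/6}.$$
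For fixed $k$, the sequence $P_ku_n$ converges uniformly along our subsequence. Hence $\mathbf 1_{t\ge T_n}u_n\to u^\nu$ in $L^3_{\rm loc}([0,2]\times\mathbb R)$. We may pass to the limit in (1.1), which proves assertion 1.

**Distinctness.** Fix $\eta\in C_c^\infty$ with $\int\eta=1$. By (5.2) and the definition of $\Sigma_{N_k}$,
$$N_{k+1}^m\Big|\int\big(P_ku_n(T_k)-g_k\big)e^{-i\xi^*(N_k)x}\eta\,dx\Big|=\nu+O(N_{k+1}^{-\varepsilon/3}),$$
uniformly in $n>k$. The same formula therefore holds for $u^\nu$. The objects $g_k$, $T_k$ and $N_k$ do not depend on $\nu$. Letting $k\to\infty$, we recover $\nu$ from the restriction of $u^\nu$ to any interval $[0,T]$. This proves assertion 3. ∎

## References

1. T. B. Benjamin, J. E. Feir, *The disintegration of wave trains on deep water*, J. Fluid Mech. 27 (1967).
2. A. Choffrut, O. Pocovnicu, *Ill-posedness of the cubic nonlinear half-wave equation and other fractional NLS on the real line*, arXiv:1601.02000.
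3. M. Christ, *Nonuniqueness of weak solutions of the nonlinear Schrödinger equation*, arXiv:math/0503366.
4. M. Christ, J. Colliander, T. Tao, *Asymptotics, frequency modulation, and low regularity ill-posedness for canonical defocusing equations*, Amer. J. Math. 125 (2003).
5. M. P. Coiculescu, S. Palasek, *Non-uniqueness of smooth solutions of the Navier–Stokes equations from critical data*, arXiv:2503.14699.
6. E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).
7. B. Harrop-Griffiths, R. Killip, M. Vişan, *Sharp well-posedness for the cubic NLS and mKdV in $H^s(\mathbb R)$*, Forum Math. Pi 12 (2024).
8. M. Ifrim, R. Martinez, D. Tataru, *Global solutions for 1D cubic defocusing dispersive equations, Part V: low regularity NLS*, arXiv:2608.17156.
9. J.-L. Joly, G. Métivier, J. Rauch, *Resonant one dimensional nonlinear geometric optics*, J. Funct. Anal. 114 (1993).
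10. C. Kenig, G. Ponce, L. Vega, *Oscillatory integrals and regularity of dispersive equations*, Indiana Univ. Math. J. 40 (1991).
11. H. Koch, D. Tataru, *A priori bounds for the 1D cubic NLS in negative Sobolev spaces*, Int. Math. Res. Not. (2007).
12. E. N. Lorenz, *The predictability of a flow which possesses many scales of motion*, Tellus 21 (1969).
13. Y. Martel, F. Merle, *Asymptotic stability of solitons for subcritical generalized KdV equations*, Arch. Ration. Mech. Anal. 157 (2001).
14. Q. Peng, *Sharp non-uniqueness of singular solutions to the one-dimensional periodic cubic nonlinear Schrödinger equation*, arXiv:2608.07866.
15. K. Seong, *Well-posedness and ill-posedness for the fourth order cubic nonlinear Schrödinger equation in negative Sobolev spaces*, arXiv:1911.03253.
16. K. Seong, *Low regularity a priori estimates for the fourth order cubic nonlinear Schrödinger equation*, arXiv:1911.04041.
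17. V. E. Zakharov, E. I. Schulman, *Degenerative dispersion laws, motion invariants and kinetic equations*, Physica D 1 (1980).
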